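\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}

\title{Fusion systems from homotopy fixed points of $p$-compact groups}
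\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{fusion system, $p$-compact group, homotopy fixed points, finite group of Lie type}
\subjclass[2020]{Primary 55R35, Secondary 20D20, 55P35}

\begin{document}

\begin{abstract}
The homotopy fixed points of a self-equivalence of a $p$-compact group are the
$p$-local analogue of a finite group of Lie type. In several families of cases,
treated one at a time, they are known to form the classifying space of a
saturated fusion system. We prove this for every prime, every $p$-compact group
and every self-equivalence, under the necessary condition that the fixed point
space have finite homotopy groups. The proof uses no classification theorem. We
also determine the Sylow subgroup and construct the extensions by field
automorphisms.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

A finite group of Lie type is the group of fixed points of an endomorphism of a
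reductive group, and this construction has a counterpart in homotopy theory.
Given a $p$-compact group $BG$ and a self-equivalence $\sigma$, one forms the
homotopy fixed point space $BG^{h\sigma}$. When $\sigma$ comes from a Steinberg
endomorphism in characteristic other than $p$, this is the $p$-completed
classifying space of the corresponding finite group, by a theorem of
Friedlander \cite[Theorem~12.2]{Fri82}. Benson \cite{Ben98} applied the
construction to an Adams operation $\psi^q$ on the exotic $2$-compact group
$DI(4)$. Levi and Oliver then built the Benson-Solomon fusion systems by hand
and showed that Benson's spaces classify them \cite[Theorem~4.5]{LO02}. Broto
and M{\o}ller proved that $BG^{h\sigma}$ classifies a saturated fusion system
when $p$ is odd, $G$ is simply connected, and $\sigma=\tau\psi^q$ with $q$ a
prime power and $\tau$ of finite order prime to $p$ \cite[Theorem~A]{BM07}.
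Their proof goes through the list of simple $p$-compact groups.

Grodal and Lahtinen study $BG^{h\sigma}$ for arbitrary $\sigma$, and they point
out that the results of this kind all rest on case-by-case arguments
\cite[\S1]{GrL}. This leaves two questions: for which pairs $(G,\sigma)$ does
one get a saturated fusion system, and is there a general reason for it? We
answer both.

After a change of base point, any given component of $BG^{h\sigma}$ is the base
point component for a pointed self-equivalence. So let $\sigma$ be pointed,
write $BG(\sigma)$ for that component, and put
\[
\Delta(\sigma)=\prod_{n\geq 2}\det\bigl(1-\sigma_*\mid\pi_n(BG)\otimes\QQ\bigr)\in\ZZ_p .
\]
When this number is nonzero, $\Delta(\sigma)_p$ denotes the largest power of $p$
dividing it.

\begin{main}\label{T:main}
Let $p$ be any prime, let $BG$ be a $p$-compact group, and let $\sigma$ be a
pointed self-equivalence of $BG$. The following are equivalent.
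\begin{enumerate}
\item[\textup{(i)}] $BG(\sigma)$ is the classifying space of a saturated fusion
system over a finite $p$-group $S$.
\item[\textup{(ii)}] All homotopy groups of $BG(\sigma)$ are finite.
\item[\textup{(iii)}] $\Delta(\sigma)\neq0$.
\end{enumerate}
When they hold, $|S|=\Delta(\sigma)_p\cdot|(\pi_0G)^\sigma|$. If moreover $G$ is
connected, then $S$ is a Sylow $p$-subgroup of the fixed points of $\sigma$ on
the normalizer of a suitable maximal torus.
\end{main}

The last statement is made precise in Proposition~\ref{P:sylow}. If $G$ is
connected, $\tau$ has finite order, and $q\in\ZZ_p^\times$ is not a root of
unity, then $\Delta(\tau\psi^q)=\prod_i(1-\epsilon_iq^{d_i})$, where the $d_i$
are the degrees of the Weyl group and the $\epsilon_i$ are roots of unity. This
is nonzero. Hence the theorem of Broto and M{\o}ller holds without its
restrictions on $p$, on $\pi_1G$, and on the order of $\tau$. For $DI(4)$,
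Theorem~\ref{T:main} produces a saturated fusion system directly from Benson's
space. We use neither the classification of $p$-compact groups nor that of the
finite simple groups.

Henke and Lynd showed that the almost simple extensions of a Benson-Solomon
system are split extensions by field automorphisms \cite{HL18}. Extensions of
this kind exist in general; Theorem~\ref{T:field} says somewhat more than the
following.

\begin{main}\label{T:fieldint}
Let $G$ be connected, let $n$ be a power of $p$, and assume
$\Delta(\sigma^n)\neq0$. Then the fusion system of $BG(\sigma^n)$ has a split
extension by a cyclic group $\gen{\gamma}$ of order $n$, in which the
centralizer of $\gamma$ is the direct product of $\gen{\gamma}$ with the fusion
system of $BG(\sigma)$.
\end{main}

Our use of extension theory follows Henke and Lynd. They reach an exotic system
through two local pieces, the centralizer of an involution and the normalizer
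of a torus, and they obtain larger systems from Oliver's extension theorem
\cite{Oli10} instead of constructing them. Similar pieces appear here in an
induction on $\dim G$. The torus normalizer supplies a Sylow subgroup. The
centralizer of an element of order $p$ is again a homotopy fixed point space,
usually for a smaller group. That group has a center and may be disconnected,
and extension theory is what allows the induction to continue. The assembly of
a fusion system from its centralizers follows \cite[\S1]{LO02} and
\cite[\S4]{BM07}. What had to be checked case by case was the Sylow property and
the comparison of cohomology rings. We deduce both from the fact that the Lang
map of $G$ has degree $\pm\Delta(\sigma)$.

Section~\ref{S:back} collects the results we quote and some first properties of
$BG(\sigma)$. In Section~\ref{S:sylow} we find a Sylow subgroup and show that
it contains Sylow subgroups of centralizers. Section~\ref{S:cent} gives the
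inductive step for a connected group with trivial center. In
Section~\ref{S:ext} we remove these two conditions and prove the main theorems.

We write $H^*(-)$ for cohomology with coefficients in $\Fp$, and we set
$H^*_\QQ(-)=H^*(-;\ZZ_p)\otimes\QQ$. Fibers and pullbacks are homotopy fibers
and homotopy pullbacks, and $\Map(A,B)_f$ is the component of $f$. The letter
$V$ always denotes $\ZZ/p$.

\section{Fusion systems and $p$-compact groups}\label{S:back}

\subsection{Background on $p$-compact groups}

A space is \emph{$\Fp$-finite} if its cohomology is finite dimensional, and its
\emph{dimension} is then the top nonzero degree. A \emph{$p$-compact group} is
a pointed connected $p$-complete space $BG$ such that $G=\Omega BG$ is
$\Fp$-finite. The group $\pi_0G$ is a finite $p$-group, the higher homotopy
groups are finitely generated $\ZZ_p$-modules, and $H^*(BG)$ is noetherian. We
write $BG_0$ for the universal cover of $BG$. A map $BH\to BG$ is a
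\emph{monomorphism} if its fiber $G/H$ is $\Fp$-finite. The first three facts
below are in \cite{DW94}, and the fourth is in \cite{DW95}.

\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{G:conn} Let $G$ be connected of dimension $d$. Then $H^*(G)$
satisfies Poincar\'e duality and $H^d(G;\ZZ_p)\cong\ZZ_p$. The ring
$H^*_\QQ(G)$ is exterior and $H^*_\QQ(BG)$ is polynomial, with indecomposables
dual to $\pi_*(G)\otimes\QQ$ and $\pi_*(BG)\otimes\QQ$. A monomorphism
$BH\to BG$ is an equivalence or has $\dim H<d$.

\item\label{G:cent} Let $P$ be a finite $p$-group. A map $BP\to BG$ is a
monomorphism if and only if it is essential on every subgroup of order $p$.
Each component of $\Map(BP,BG)$ is a $p$-compact group, and evaluation at the
base point is a monomorphism from it to $BG$. On the null component, evaluation
is an equivalence. The set $[BV,BG]$ is finite.

\item\label{G:torus} Let $G$ be connected. There is a maximal torus
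$i\colon BT\to BG$, unique up to equivalence over $BG$. Its space of
self-equivalences over $BG$ is equivalent to a finite group $W$, which acts
faithfully on $L=\pi_2(BT)$, and $H^*_\QQ(BG)\cong H^*_\QQ(BT)^W$. For each
$p$-subgroup $U\leq W$, the map $BT_{hU}\to BG$ is a monomorphism.

\item\label{G:center} Let $G$ be connected. Then $\Map(BG,BG)_{\id}=BZ$, where
the center $Z$ is the product of a $p$-compact torus and a finite abelian
$p$-group. The Borel construction $B\bar G=BG_{hBZ}$ is a connected $p$-compact
group with trivial center, and $\dim\bar G\leq\dim G$. If $Z$ is trivial and
$y\colon BV\to BG$ is essential, then $\Map(BV,BG)_y\to BG$ is not an
equivalence.
\end{enumerate}

\subsection{Background on fusion systems}

Our terminology for fusion systems is that of \cite{AKO11}. A saturated fusion
system $\F$ over a finite $p$-group $S$ has a unique centric linking system
\cite{Che13,Oli13,GL16}. The $p$-completed nerve of the linking system is the
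classifying space $B\F$, and it comes with a map $\theta\colon BS\to B\F$. We
call a space \emph{$p$-local finite} (over $S$) if it is equivalent to some
$B\F$. The space determines $\F$ up to isomorphism \cite[Theorem~7.4]{BLO03}.

\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F:maps} For a finite $p$-group $P$, every map $BP\to B\F$ is
homotopic to $\theta\circ B\rho$ for some $\rho\in\Hom(P,S)$. Two homomorphisms
give homotopic maps if and only if they differ by a morphism of $\F$. If
$\rho(P)$ is fully centralized, then the component of $\theta\circ B\rho$ is
equivalent to $BC_\F(\rho(P))$, compatibly with the maps from $BC_S(\rho(P))$.
If $P\leq S$ is $\F$-centric, then $BZ(P)\to\Map(BP,B\F)_{\theta|_{BP}}$ is an
equivalence \cite[Theorems~4.4 and~6.3]{BLO03}.

\item\label{F:stable} The map $\theta$ identifies $H^*(B\F)$ with the
noetherian ring of $\F$-stable elements in $H^*(BS)$, and $B\F$ is a stable
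summand of $BS$ \cite[\S5]{BLO03}.

\item\label{F:lim} The nerve of the linking system is a homotopy colimit of the
spaces $BP$ over the orbit category of $\F$-centric subgroups
\cite[Proposition~2.2]{BLO03}. The functor $P\mapsto Z(P)$ on this category has
vanishing $\varprojlim^2$ \cite[Theorem~3.4]{Oli13}. A proof independent of the
classification of finite simple groups is given in \cite[Theorem~1.1]{GL16}.

\item\label{F:LO} A fusion system $\F$ over $S$ is saturated if there is a set
$\mathfrak X$ of elements of order $p$ with the following properties. Every
element of order $p$ is $\F$-conjugate to a member of $\mathfrak X$. If $x'$ is
$\F$-conjugate to $x\in\mathfrak X$, then some morphism $C_S(x')\to C_S(x)$ in
$\F$ sends $x'$ to $x$. For each $x\in\mathfrak X$, the system $C_\F(x)$ is
saturated \cite[Proposition~1.1]{LO02}.
\end{enumerate}

We need the extension theory in its topological form. For part (a), see
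\cite[\S4]{BCGLO07} and \cite[Theorem~A]{BLO14}; its algebraic form is
\cite[Theorem~9]{Oli10}. Part (b) is \cite[Theorem~6.13]{BCGLO07}.

\begin{theorem}\label{T:ext}
Let $Y$ and $Y'$ be connected $p$-complete spaces.
\begin{enumerate}
\item[\textup{(a)}] Let $Y'\to Y$ be a regular covering whose group $\pi$ is a
finite $p$-group. Then $Y$ is $p$-local finite if and only if $Y'$ is. In that
case the fusion system of $Y'$ is normal of $p$-power index in that of $Y$, and
the quotient of their Sylow subgroups is $\pi$.
\item[\textup{(b)}] If $Y'$ is $p$-local finite, $A$ is a finite abelian
$p$-group, and $Y$ is the fiber of a map $Y'\to K(A,2)$, then $Y$ is $p$-local
finite.
\end{enumerate}
\end{theorem}

\subsection{Background on Smith theory}

Let $\mathrm T$ be Lannes' functor for $V$. It is exact, and it splits as
$\mathrm TM=M\oplus\bar{\mathrm T}M$. Fix a generator $v$ of $H^2(BV)$.

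\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S:T} Let $Y$ be $p$-complete with noetherian cohomology, and assume
that $\Map(BV,Y)$ is $p$-complete with cohomology of finite type. Then
$\mathrm TH^*(Y)\cong H^*(\Map(BV,Y))$ \cite[\S3.3]{Lan92}.

\item\label{S:lf} If $M$ is an unstable module with $\bar{\mathrm T}M=0$, then
every element of $M$ generates a finite module over the Steenrod algebra
\cite[Theorem~6.2.1]{Sch94}.

\item\label{S:loc} Let $E\to BV$ have $p$-complete, $\Fp$-finite fiber, and
assume that its space $\Lambda$ of sections is $p$-complete. Then evaluation
$\Lambda\times BV\to E$ induces an isomorphism in cohomology after $v$ is
inverted; see \cite{DW91} and \cite[\S4]{DW94}.
\end{enumerate}

\subsection{Homotopy fixed points}\label{SS:hfp}

For a self-equivalence $\sigma$ of a space $X$, the space $X^{h\sigma}$
consists of a point $x$ together with a path from $x$ to $\sigma(x)$. It is the
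homotopy fixed point space of an action of $\ZZ$. Its formation therefore
preserves fiber sequences and commutes with $\Map(A,-)$. A point of
$X^{h\sigma}$ amounts to a base point of $X$ and a way of making $\sigma$
pointed.

The fiber of $BG^{h\sigma}\to BG$ is $G$, and the connecting map
$\Omega BG\to G$ is the \emph{Lang map} $g\mapsto g^{-1}\sigma(g)$. The long
exact homotopy sequence shows that conditions (ii) and (iii) of
Theorem~\ref{T:main} are equivalent. If $G$ is connected, then so is
$BG^{h\sigma}$, and the Lang map has degree $\pm\Delta(\sigma)$ by
\ref{G:conn}. In general, taking fixed points in $BG_0\to BG\to B\pi_0G$ gives
a regular covering
\begin{equation}\label{E:cover}
BG_0(\sigma)\longrightarrow BG(\sigma)\quad\text{with group }(\pi_0G)^\sigma .
\end{equation}
Both spaces are $p$-complete by the fiber lemma \cite[II.5.1]{BK72}. Their
cohomology rings are finite over $H^*(BG)$ by the Serre spectral sequence, and
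so are noetherian. When $\Delta(\sigma)\neq0$, we abbreviate
\[
o(\sigma)=\Delta(\sigma)_p\cdot|(\pi_0G)^\sigma| .
\]

\begin{lemma}\label{L:eigen}
Let $BH\to BG$ be a monomorphism of connected $p$-compact groups which commutes
up to homotopy with self-equivalences $\tau$ and $\sigma$. If
$\Delta(\sigma)\neq0$, then $\Delta(\tau)\neq0$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_r$ be homogeneous polynomial generators of $R=H^*_\QQ(BH)$.
The ideal $I$ generated by all the elements $a-\tau^*a$ is generated by the
$x_i-\tau^*x_i$. Since $\Delta(\sigma)\neq0$, the elements $a-\sigma^*a$
generate the augmentation ideal of $H^*_\QQ(BG)$. By the Serre spectral
sequence, $R$ is finite over that ring, so $R/I$ is finite dimensional. Hence
the $x_i-\tau^*x_i$ form a regular sequence. They have the same degrees as the
$x_i$, so $R/I$ has Poincar\'e series $1$. Thus $1-\tau^*$ is surjective on the
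indecomposables of $R$.
\end{proof}

\emph{From here to the end of Section~\ref{S:cent}, $G$ is connected of
dimension $d$, $\Delta(\sigma)\neq0$, and $Y=BG(\sigma)=BG^{h\sigma}$. For a
map $f$ to $Y$, we write $\bar f$ for its composite with $Y\to BG$.}

\begin{lemma}\label{L:maps}
Let $P$ be a finite $p$-group.
\begin{enumerate}
\item[\textup{(a)}] A map $f\colon BP\to Y$ is null if and only if $\bar f$ is
null, and the null component of $\Map(BP,Y)$ is equivalent to $Y$.
\item[\textup{(b)}] For a surjection $P\to Q$, the map
$\Map(BQ,Y)\to\Map(BP,Y)$ is an equivalence onto a union of components.
\item[\textup{(c)}] The set $[BV,Y]$ is finite. For $y\colon BV\to Y$, we have
$\Map(BV,Y)_y=BH(\tau)$, where $BH=\Map(BV,BG)_{\bar y}$ and $\tau$ is
composition with $\sigma$, pointed by $y$. Moreover, $\Delta(\tau)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Map(BP,Y)=\Map(BP,BG)^{h\sigma}$. By \ref{G:cent}, the part of this
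space lying over the null component of $\Map(BP,BG)$ is $Y$, which proves (a).
Part (b) follows from (a), applied to the kernel of $P\to Q$, by Zabrodsky's
lemma \cite[\S3]{Dwy96}. Part (c) follows from \ref{G:cent} and from
Lemma~\ref{L:eigen} applied to $BH_0\to BG$.
\end{proof}

\section{Sylow subgroups}\label{S:sylow}

\subsection{The index of a finite subgroup}

Let $P$ be a finite $p$-group, and let $f\colon BP\to Y$ be a map such that
$\bar f$ is a monomorphism. On fibers over $BG$, it induces a map
$\lambda\colon G/P\to G$. The degree of $\lambda$ plays the role of the index
of $P$.

\begin{lemma}\label{L:index}
The space $G/P$ has dimension $d$, and $H^d(G/P)\cong\Fp$. The order of $P$
divides $\Delta(\sigma)_p$, with equality if and only if $\lambda^*$ is nonzero
on $H^d(G)$.
\end{lemma}

\begin{proof}
Let $n=\dim G/P$. A finitely generated $\ZZ_pP$-module $A$ is an inverse limit
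of finite modules with trivial composition factors, so $H^i(G/P;A)=0$ for
$i>n$. Hence $H^n(G/P;-)$ is right exact on such modules. Since $G\to G/P$ is a
regular covering with group $P$, we have $H^*(G/P;\ZZ_pP)=H^*(G;\ZZ_p)$. It
follows that $d\leq n$, and that the transfer
\[
H^n(G;\ZZ_p)\longrightarrow H^n(G/P;\ZZ_p)
\]
is surjective. Its target is nonzero, so $n=d$.

The group $P$ acts trivially on $H^d(G;\ZZ_p)\cong\ZZ_p$, because the action
factors through $\pi_1(BG)=1$. So the transfer followed by pullback is
multiplication by $|P|$. Thus the transfer is an isomorphism, and $G\to G/P$
has degree $|P|$ up to a unit. The composite $G\to G/P\to G$ is the map of
fibers induced by the inclusion of a point in $Y$, so it is the Lang map.
Therefore $\lambda$ has degree $\Delta(\sigma)/|P|$ up to a unit, and this
degree lies in $\ZZ_p$. Reduction modulo $p$ gives the last assertion.
\end{proof}

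\begin{lemma}\label{L:split}
Assume that $|P|=\Delta(\sigma)_p$. For each map $u\colon B\to BG$, the
homomorphism
\[
H^*(B\times_{BG}Y)\longrightarrow H^*(B\times_{BG}BP)
\]
has an $H^*(B)$-linear retraction which commutes with the action of
$\pi_1(\Map(B,BG),u)$.
\end{lemma}

\begin{proof}
We work with local systems of complexes of $\Fp$-vector spaces on $BG$, that
is, with functors from $BG$ to the derived $\infty$-category of $\Fp$. For a
space $E$ over $BG$, let $\C_E$ be the local system of cochain algebras of the
fibers. Then $H^*(B;u^*\C_E)=H^*(B\times_{BG}E)$, naturally in $u$. So it
suffices to show that $f^*\colon\C_Y\to\C_{BP}$ has a retraction.

By Lemma~\ref{L:index}, the top cohomology of $\C_{BP}$ is $\Fp$ in degree $d$,
and it is constant because $BG$ is simply connected. Truncation thus gives a
map $\int\colon\C_{BP}\to\Fp[-d]$. Consider
\[
\C_Y\xrightarrow{\ f^*\ }\C_{BP}\longrightarrow\Hom(\C_Y,\Fp[-d]),
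\]
where the second map sends $c$ to $a\mapsto\int c\cdot f^*a$. On the cohomology
of a fiber, the composite is adjoint to the pairing
$(b,a)\mapsto\int\lambda^*(ba)$ on $H^*(G)$. This pairing is perfect by
\ref{G:conn} and Lemma~\ref{L:index}. Hence the composite is an equivalence,
and $f^*$ has a retraction.
\end{proof}

\subsection{The normalizer of a maximal torus}

Keep the notation of \ref{G:torus}. The map $\sigma\circ i$ is again a maximal
torus, so $\sigma\circ i\simeq i\circ\phi$ for some self-equivalence $\phi$ of
$BT$. The automorphisms of $L$ obtained in this way form a coset $\Phi$ of $W$
in $N_{GL(L)}(W)$. By Lemma~\ref{L:eigen}, $L/(1-\phi)L$ is finite for every
$\phi\in\Phi$.

Let $\T\simeq BW$ be the $\infty$-groupoid of maximal tori, regarded as spaces
over $BG$, and let $BN\to\T$ be the tautological fibration with fiber $BT$.
Thus $BN=BT_{hW}$ is the normalizer of the torus. Composition with $\sigma$
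acts on $\T$ and on $BN$, and the maps $\T\leftarrow BN\to BG$ are equivariant.
The space $\T^{h\sigma}$ is the groupoid of the conjugation action of $W$ on
$\Phi$. The fiber of $BN^{h\sigma}\to\T^{h\sigma}$ over $\phi$ is
$BT^{h\phi}\simeq B(L/(1-\phi)L)$. Hence $BN^{h\sigma}$ has one component
$B\Gamma_\phi$ for each $W$-class in $\Phi$, where $\Gamma_\phi$ is a finite
group with an exact sequence
\[
1\to L/(1-\phi)L\to\Gamma_\phi\to C_W(\phi)\to1 .
\]
Each $B\Gamma_\phi$ maps to $Y$. The count in the next proof is the one behind
Steinberg's formula for the number of rational maximal tori \cite[\S14]{Ste68}.

\begin{proposition}\label{P:sylow}
For some $\phi\in\Phi$, a Sylow $p$-subgroup $S$ of $\Gamma_\phi$ has order
$\Delta(\sigma)_p$. If $f\colon BS\to Y$ is the resulting map, then $\bar f$ is
a monomorphism.
\end{proposition}

\begin{proof}
Let $S$ be a Sylow $p$-subgroup of any $\Gamma_\phi$, and let $U$ be its image
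in $W$. The map $BS\to BG$ factors through $BT_{hU}$, and the fiber of
$BS\to BT_{hU}$ is the fiber $T$ of $BT^{h\phi}\to BT$. So $BS\to BG$ is a
monomorphism by \ref{G:torus}. By Lemma~\ref{L:index},
$|S|\leq\Delta(\sigma)_p$.

Molien's formula for the coset $\Phi$ reads
\[
\frac1{|W|}\sum_{\phi\in\Phi}\frac1{\det(1-t\phi)}
=\sum_{n\geq0}\tr\bigl(\sigma^*\mid H^{2n}_\QQ(BG)\bigr)t^n
=\prod_{n\geq1}\frac1{\det\bigl(1-t^n\sigma_*\mid\pi_{2n}(BG)\otimes\QQ\bigr)} .
\]
No term on the left has a pole at $t=1$. Setting $t=1$ and summing over
$W$-classes, we get
\[
\sum_{[\phi]}\frac{\Delta(\sigma)}{|C_W(\phi)|\det(1-\phi)}=1 .
\]
Some term of this sum has $p$-adic valuation at most $0$. Its denominator
equals $|\Gamma_\phi|$ up to a $p$-adic unit, so $|S|\geq\Delta(\sigma)_p$ for
this $\phi$.
\end{proof}

\subsection{Sylow subgroups of centralizers}

\emph{For the rest of this section and the next, fix $f\colon BS\to Y$ as in
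Proposition~\ref{P:sylow}.}

The following argument adapts a familiar principle of Smith theory: an
equivariant map of degree prime to $p$ has degree prime to $p$ on some
component of the fixed point set.

\begin{proposition}\label{P:centsylow}
Let $y\colon BV\to Y$ be a map, and write $\Map(BV,Y)_y=BH(\tau)$ as in
Lemma~\textup{\ref{L:maps}(c)}. Then there is $\rho\in\Hom(V,S)$ such that
$f\circ B\rho\simeq y$ and $|C_S(\rho(V))|=o(\tau)$.
\end{proposition}

\begin{proof}
Put $\pi=\pi_0H$ and $e=\dim H$. For a space $E$ over $BG$, let $\Lambda(E)$ be
the fiber of $\Map(BV,E)\to\Map(BV,BG)$ over $\bar y$. This is the space of
sections of the pullback of $E$ along $\bar y$, and $\pi$ acts on its
cohomology by monodromy. We have
\[
\Lambda(Y)\simeq H\qquad\text{and}\qquad
\Lambda(BS)\simeq\coprod_\rho H/C_S(\rho(V)),
\]
where $\rho$ runs over the $S$-classes of homomorphisms $V\to S$ with
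$\bar f\circ B\rho\simeq\bar y$. Each map $BC_S(\rho(V))\to BH$ is a
monomorphism by \ref{G:cent}, since its composite to $BG$ is one. Thus
\ref{S:loc} applies to both pullbacks. Write $A=H^*(BV)[v^{-1}]$, with trivial
action of $\pi$. By Lemma~\ref{L:split} with $u=\bar y$, the map
\[
f^*\otimes1\colon H^*(\Lambda(Y))\otimes A\longrightarrow H^*(\Lambda(BS))\otimes A
\]
has a $\pi$-equivariant retraction $r$.

Let $K\simeq H_0$ be the component of $\Lambda(Y)$ containing $y$. Its
stabilizer in $\pi$ is $\pi^\tau$. Let $\omega$ be a generator of $H^e(K)$,
extended by zero on the other components. It is fixed by the $p$-group
$\pi^\tau$. Let $\epsilon$ be the linear form on $H^*(\Lambda(Y))\otimes A$
which reads off the coefficient of $\omega\otimes1$. Then $\epsilon$ is
$\pi^\tau$-invariant, and
\[
1=\epsilon r(f^*\omega\otimes1)=\sum_{K'}\epsilon r\bigl((f^*\omega)|_{K'}\otimes1\bigr),
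\]
where $K'$ runs over the components of $\Lambda(BS)$ that map to $K$. The
summands are constant on $\pi^\tau$-orbits, so the nontrivial orbits contribute
zero. Hence there is a component $K'$ which is fixed by $\pi^\tau$ and on which
$f^*\omega$ is nonzero.

Let $K'$ lie in $H/P$, where $P=C_S(\rho(V))$. Since $K'$ maps to $K$, we have
$f\circ B\rho\simeq y$. A base point in $K'$ gives a pointed map
$BP\to BH(\tau)$. The image of $P$ in $\pi$ lies in $\pi^\tau$ and is the
stabilizer of $K'$, so it equals $\pi^\tau$. Let $P_0$ be the kernel of
$P\to\pi$. Then $BP_0$ maps to $BH_0(\tau)$, and $K'\to K$ is the induced map
$H_0/P_0\to H_0$ of fibers over $BH_0$. It is nonzero on $H^e$, so
$|P_0|=\Delta(\tau)_p$ by Lemma~\ref{L:index} applied to $H_0$. Therefore
$|P|=o(\tau)$.
\end{proof}

\section{Centralizers}\label{S:cent}

Let $\F$ be the fusion system over $S$ whose morphisms are the injective
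homomorphisms $\alpha\colon P\to Q$ such that
$f|_{BQ}\circ B\alpha\simeq f|_{BP}$.

\begin{lemma}\label{L:descend}
Let $P$ be a finite $p$-group, and let $\alpha,\beta\in\Hom(P,S)$. Then
$f\circ B\alpha\simeq f\circ B\beta$ if and only if $\beta=\chi\circ\alpha$ for
some $\chi\in\Hom_\F(\alpha(P),S)$.
\end{lemma}

\begin{proof}
Assume that the two maps are homotopic. If $\alpha(g)=1$, then $f$ is null on
$B\gen{\beta(g)}$ by Lemma~\ref{L:maps}(b), and so $\beta(g)=1$ because
$\bar f$ is a monomorphism. By symmetry, $\ker\alpha=\ker\beta$. The induced
isomorphism $\alpha(P)\to\beta(P)$ lies in $\F$, again by
Lemma~\ref{L:maps}(b). The converse is clear.
\end{proof}

\begin{proposition}\label{P:step}
Assume that for every essential map $y\colon BV\to Y$, the space
$\Map(BV,Y)_y=BH(\tau)$ is $p$-local finite over a group of order $o(\tau)$.
Then $\F$ is saturated and $Y\simeq B\F$.
\end{proposition}

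\begin{proof}
By Lemma~\ref{L:split} with $u=\id$, the map $H^*(Y)\to H^*(BS)$ has an
$H^*(BG)$-linear retraction $r$. If $S=1$, it follows that $Y$ is contractible.
So assume $S\neq1$.

For $x\in S$ of order $p$, define $\mu_x\colon C_S(x)\times V\to S$ by
$\mu_x(g,k)=gx^k$. The adjoint of $f\circ B\mu_x$ is a map
$f_x\colon BC_S(x)\to Y_x$, where $Y_x$ is an essential component of
$\Map(BV,Y)$. Its composite with evaluation is the restriction of $f$. By
hypothesis, $Y_x\simeq B\F_x$ for a saturated fusion system $\F_x$ over some
group $R_x$. By \ref{F:maps}, $f_x$ is induced by a homomorphism
$C_S(x)\to R_x$, which is injective since $\bar f$ is a monomorphism. Let
$\mathfrak X$ be the set of those $x$ for which it is an isomorphism. For
$x\in\mathfrak X$, we identify $R_x$ with $C_S(x)$ and $f_x$ with $\theta$. By
Proposition~\ref{P:centsylow},
\begin{equation}\label{E:all}
\text{every essential component of $\Map(BV,Y)$ is $Y_x$ for some $x\in\mathfrak X$.}
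\end{equation}

\smallskip
\emph{Step 1: $\F$ is saturated.} We verify \ref{F:LO}. Elements $x$ and $x'$
of order $p$ are $\F$-conjugate exactly when $Y_x=Y_{x'}$, so the first
condition follows from \eqref{E:all}.

Let $x'$ be $\F$-conjugate to $x\in\mathfrak X$. By \ref{F:maps},
$f_{x'}\simeq f_x\circ B\alpha$ for some homomorphism
$\alpha\colon C_S(x')\to C_S(x)$. Taking adjoints and applying
Lemma~\ref{L:descend}, we find a morphism $\chi$ of $\F$ with
$\chi\circ\mu_{x'}=\mu_x\circ(\alpha\times\id)$. Then $\chi$ maps $C_S(x')$ to
$C_S(x)$, and $\chi(x')=x$. This is the second condition.

Let $x\in\mathfrak X$, let $P\leq C_S(x)$, and let $\alpha\colon P\to C_S(x)$
be a homomorphism. By \ref{F:maps}, $\alpha$ lies in $\F_x$ if and only if
$f_x|_{BP}\simeq f_x\circ B\alpha$. By adjunction and Lemma~\ref{L:descend},
this holds if and only if $\alpha$ extends to a morphism of $\F$ on $P\gen{x}$
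which fixes $x$. Hence $C_\F(x)=\F_x$, and this system is saturated.

We conclude that $\F$ is saturated. The second condition also shows that
$\gen{x}$ is fully centralized for each $x\in\mathfrak X$.

\smallskip
\emph{Step 2: $f$ extends to a map $h\colon B\F\to Y$.} Let $P$ be
$\F$-centric. We claim that $BZ(P)\to\Map(BP,Y)_{f|_{BP}}$ is an equivalence.
Choose $x\in Z(P)$ of order $p$. By Step~1, we may replace $P$ by an
$\F$-conjugate and assume that $x\in\mathfrak X$. Then $P$ is $\F_x$-centric.
Applying Lemma~\ref{L:maps}(b) to the surjection $\mu_x\colon P\times V\to P$,
we obtain
\[
\Map(BP,Y)_{f|_{BP}}\simeq\Map(BP\times BV,Y)_{f\circ B\mu_x}
=\Map(BP,Y_x)_{f_x|_{BP}} ,
\]
compatibly with the maps from $BZ(P)$. The claim now follows from \ref{F:maps}.

By the definition of $\F$, the maps $f|_{BP}$ are compatible up to homotopy
over the orbit category. The obstructions to extending them over the homotopy
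colimit lie in $\varprojlim^{j+1}$ of the $j$th homotopy groups of these
mapping spaces, for $j\geq1$ \cite{Woj87}. By the claim and \ref{F:lim}, they
all vanish. Since $Y$ is $p$-complete, we get $h\colon B\F\to Y$ with
$h\circ\theta\simeq f$.

\smallskip
\emph{Step 3: $h$ is an equivalence.} By \ref{F:maps} and \eqref{E:all}, $h$
induces a bijection between the essential components of $\Map(BV,B\F)$ and
those of $\Map(BV,Y)$. For $x\in\mathfrak X$, the corresponding map of
components is a map $BC_\F(x)\to B\F_x$ under $BC_S(x)$. As $C_\F(x)=\F_x$, it
is a cohomology isomorphism by \ref{F:stable}. The null components are $B\F$
and $Y$. By \ref{S:T}, which applies to $Y$ by Lemma~\ref{L:maps}(c), the map
$\bar{\mathrm T}(h^*)$ is an isomorphism.

The map $h^*$ is injective, since $f^*$ is. Let $M$ be its cokernel. Then
$\bar{\mathrm T}M=0$ by exactness. Moreover, $M$ is isomorphic as an
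$H^*(BG)$-module to the kernel of $r$ on $H^*(B\F)$, which is a submodule of
$H^*(BS)$. The ring $H^*(BS)$ is finite over $H^*(BG)$, and it has positive
depth by Duflot's theorem \cite{Duf81}. So there is a class $a\in H^{2e}(BG)$,
with $e>0$, which acts injectively on $H^*(BS)$, and hence on $M$.

Let $m\in M$ be homogeneous, and let $p^j>\deg m$. The Cartan formula and
instability give
\[
P^{ep^k}(a^{p^k}m)=a^{p^{k+1}}m\qquad\text{for all }k\geq j,
\]
where $P^i=Sq^{2i}$ if $p=2$. Thus the module over the Steenrod algebra
generated by $a^{p^j}m$ contains $a^{p^k}m$ for all $k\geq j$. This module is
finite by \ref{S:lf}, so $a^{p^k}m=0$ for large $k$, and hence $m=0$. Therefore
$M=0$, and $h$ is a cohomology isomorphism between $p$-complete spaces.
\end{proof}

\section{Extensions}\label{S:ext}

We now drop the standing assumptions. We first pass from a group with trivial
center to an arbitrary connected group, and then to a disconnected one. The
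last subsection treats field automorphisms.

\subsection{Central extensions}

Let $G$ be connected. The fiber sequence $BG\to B\bar G\to B^2Z$ of
\ref{G:center} is functorial for equivalences of $BG$. Hence $\sigma$ acts on
it, and we write $\bar\sigma$ for the induced self-equivalence of $B\bar G$.

\begin{lemma}\label{L:central}
Assume that $G$ is connected and $\Delta(\sigma)\neq0$. Then
$\Delta(\bar\sigma)\neq0$. If $B\bar G(\bar\sigma)$ is $p$-local finite, then
so is $BG(\sigma)$.
\end{lemma}

\begin{proof}
The rational homotopy groups of $BZ$, $BG$ and $B\bar G$ lie in even degrees,
so they form short exact sequences. Hence
\[
\Delta(\sigma)=\Delta(\bar\sigma)\det(1-\sigma_*\mid\pi_1Z),
\]
and both factors are nonzero. Taking fixed points gives a fiber sequence of
connected spaces
\[
BG(\sigma)\longrightarrow B\bar G(\bar\sigma)\longrightarrow B=(B^2Z)^{h\sigma}.
\]
The only nontrivial homotopy groups of $B^2Z$ are the finite $p$-group $\pi_0Z$
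in degree $2$ and the free $\ZZ_p$-module $\pi_1Z$ in degree $3$. As
$1-\sigma_*$ is injective on $\pi_1Z$, the groups $\pi_1B$ and $A=\pi_2B$ are
finite $p$-groups, and the higher homotopy groups of $B$ vanish. Let $Y'$ be
the pullback to $B\bar G(\bar\sigma)$ of the universal cover $K(A,2)$ of $B$.
Then $BG(\sigma)$ is the fiber of $Y'\to K(A,2)$. In particular, $Y'$ is
connected. It is $p$-local finite by Theorem~\ref{T:ext}(a), and so
$BG(\sigma)$ is $p$-local finite by Theorem~\ref{T:ext}(b).
\end{proof}

\subsection{Extensions by $p$-groups}

\begin{lemma}\label{L:order}
Assume that $BG(\sigma)$ is $p$-local finite over $R$. Then
$\Delta(\sigma)\neq0$ and $|R|=o(\sigma)$. If $G$ is connected, then $R$ is
isomorphic to the group $S$ of Proposition~\textup{\ref{P:sylow}}.
\end{lemma}

\begin{proof}
By Theorem~\ref{T:ext}(a), the universal cover of $BG(\sigma)$ is $p$-local
finite. Its integral homology groups in positive degrees are finite by
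\ref{F:stable}, and hence so are its homotopy groups. Thus
$\Delta(\sigma)\neq0$.

By \eqref{E:cover} and Theorem~\ref{T:ext}(a), we may now assume that $G$ is
connected. The map $BR\to BG(\sigma)$ is essential on each subgroup of order
$p$ by \ref{F:maps}. So $BR\to BG$ is a monomorphism by Lemma~\ref{L:maps}(a)
and \ref{G:cent}, and $|R|\leq\Delta(\sigma)_p$ by Lemma~\ref{L:index}. On the
other hand, the map $f$ of Proposition~\ref{P:sylow} is induced by an injective
homomorphism $S\to R$, and $|S|=\Delta(\sigma)_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By \S\ref{SS:hfp} and Lemma~\ref{L:order}, it remains to show that (iii)
implies (i). We use induction on $d=\dim G$.

Suppose first that $G$ is connected with trivial center. Let
$y\colon BV\to BG(\sigma)$ be essential, and write its component as $BH(\tau)$.
Then $\bar y$ is essential and $\Delta(\tau)\neq0$ by Lemma~\ref{L:maps}. Also
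$\dim H<d$ by \ref{G:center} and \ref{G:conn}. By induction and
Lemma~\ref{L:order}, $BH(\tau)$ is $p$-local finite over a group of order
$o(\tau)$. So $BG(\sigma)$ is $p$-local finite by Proposition~\ref{P:step}.
(When $d=0$ there is no essential $y$, and this starts the induction.)

Suppose next that $G$ is connected. Then $\bar G$ is connected with trivial
center and has dimension at most $d$, so the result follows from
Lemma~\ref{L:central}. Finally, let $G$ be arbitrary. We have just shown that
$BG_0(\sigma)$ is $p$-local finite, and the same then holds for $BG(\sigma)$ by
\eqref{E:cover} and Theorem~\ref{T:ext}(a).
\end{proof}

\begin{remark}
Unstable Adams operations are defined more generally on $p$-local compact
groups \cite{JLL12}, but Theorem~\ref{T:main} does not extend to that setting.
Let $p=3$, let $X$ be the $3$-completion of $B\Sigma_3$, and let $\sigma=\id$.
Since $X$ is simply connected with finite homotopy groups, $X^{h\sigma}$ is
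connected with finite homotopy groups. The space $\Map(BV,X)$ has one essential
component, which is equivalent to $BV$. So $\Map(BV,X^{h\sigma})$ has three
essential components, each equivalent to $BV$. Suppose $X^{h\sigma}$ were
$3$-local finite over $S$. Applying \ref{F:maps} to a central element of order
$3$ gives $|S|=3$. But then there are only two nontrivial homomorphisms
$V\to S$, a contradiction.
\end{remark}

\subsection{Extensions by field automorphisms}

Let $G$ be connected, let $n$ be a power of $p$, and assume that
$\Delta(\sigma^n)\neq0$. For each divisor $j$ of $n$, the number
$\Delta(\sigma^j)$ divides $\Delta(\sigma^n)$. So
$Y_j=BG(\sigma^j)$ classifies a saturated fusion system $\F_j$ over a group
$S_j$, by Theorem~\ref{T:main}. The group $C=\ZZ/n$ acts on $Y_n=BG^{h(n\ZZ)}$,
with its generator acting as $\sigma$. The homotopy fixed point space of the
subgroup of index $j$ is $Y_j$.

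\begin{theorem}\label{T:field}
The Borel construction $(Y_n)_{hC}$ is the classifying space of a saturated
fusion system $\widehat\F$ over a group $\widehat S$. The system $\F_n$ is
normal of $p$-power index in $\widehat\F$, and $\widehat S/S_n\cong C$.
Furthermore:
\begin{enumerate}
\item[\textup{(a)}] The coset of $S_n$ corresponding to $\sigma$ contains
elements of order $n$, and they are all $\widehat\F$-conjugate. In particular,
$\widehat S$ splits over $S_n$.
\item[\textup{(b)}] If $\gamma$ is such an element and $\gen{\gamma}$ is fully
centralized, then $C_{\widehat\F}(\gamma)\cong\gen{\gamma}\times\F_1$.
\item[\textup{(c)}] If $S_n\neq1$ and $Z(\F_n)=1$, then $C$ maps injectively to
the group $\Out(B\F_n)$ of homotopy classes of self-equivalences.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertions follow from Theorem~\ref{T:ext}(a). Let
$\widehat Y=(Y_n)_{hC}$, and let $\mathcal M\subseteq\Map(BC,\widehat Y)$ be
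the preimage of $\Map(BC,BC)_{\id}\simeq BC$. The fiber of $\mathcal M$ over
the identity is the space $Y_n^{hC}=Y_1$ of sections. Composition gives a map
\[
\Map(BC,BC)_{\id}\times Y_1\longrightarrow\mathcal M
\]
over $\Map(BC,BC)_{\id}$ which is the identity on that fiber. Hence
$\mathcal M\simeq BC\times Y_1$, and this space is nonempty and connected. By
\ref{F:maps}, the components of $\mathcal M$ correspond to the
$\widehat\F$-classes of sections $C\to\widehat S$. This proves (a). It also
gives $BC_{\widehat\F}(\gamma)\simeq BC\times B\F_1$, which proves (b), since a
classifying space determines its fusion system.

Under the hypotheses of (c), the space of self-equivalences of $Y_n$ has
contractible components \cite[Theorem~8.1]{BLO03}. If the subgroup of order $p$
in $C$ had trivial image in $\Out(Y_n)$, then its action would be equivalent to
the trivial one, and we would have $Y_{n/p}\simeq\Map(BV,Y_n)$. But $Y_{n/p}$
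is connected, while $\Map(BV,Y_n)$ is not, because $S_n\neq1$.
\end{proof}

Theorem~\ref{T:fieldint} is contained in Theorem~\ref{T:field}. For $G=DI(4)$,
$\sigma=\psi^5$ and $n=2^l$, the system $\F_n$ is $\F_{\Sol}(5^{2^l})$ by
\cite[Theorem~4.5]{LO02}. In that case the injection in (c) is an isomorphism,
by the theorem of Henke and Lynd \cite{HL18}.

\end{document}
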